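\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{cor*}{Corollary}

\newcommand{\CH}{\mathbb C H^m}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\UU}{\mathbb U}
\newcommand{\sca}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Rigidity of the complex hyperbolic space.]{Mass and Einstein rigidity of the complex hyperbolic space, without K\"ahler assumption.}
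\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a positive mass theorem for Riemannian spin manifolds asymptotic to the complex hyperbolic space, with no complex structure assumed. In all large dimensions, we show that the complex hyperbolic space is the only Einstein spin manifold with these asymptotics.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The purpose of this paper is to remove the K\"ahler assumption from the rigidity theory of the complex hyperbolic space, due to Herzlich \cite{Her}, Boualem--Herzlich \cite{BH} and Maerten--Minerbe \cite{MM}. We first explain where the question comes from.

Witten's proof of the positive mass theorem \cite{Wit} was carried over to the real hyperbolic space in \cite{MO,AD,Wan,CH}. One of its main consequences is a global uniqueness theorem for the Einstein equation: the hyperbolic space is the only conformally compact Einstein manifold whose conformal infinity is the round sphere. This is due to Andersson--Dahl \cite{AD} for spin manifolds; see \cite{Qin,LQS} for the general case.

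The same question arises for the complex hyperbolic space $(\CH,g_0)$, $m\ge2$, whose conformal infinity is the standard CR sphere. Biquard \cite{Biq} proved that $g_0$ is \emph{locally} unique among Einstein metrics with this conformal infinity. Global uniqueness is a stated motivation of \cite{BH}, but the theorems of \cite{Her,BH,MM} concern K\"ahler metrics. Listing \cite{Lis} allows almost Hermitian structures, under a curvature bound that involves the derivative of the almost complex structure. As far as we know, the only global result for general Einstein metrics is that of Rollin \cite{Rol}, who proved uniqueness on the ball of $\mathbb C^2$. His proof relies on Seiberg--Witten theory and is specific to real dimension four.

There is a basic obstacle to a Riemannian theory. Since $\CH$ is not static, Corvino's theorem \cite{Cor} provides compactly supported perturbations of $g_0$ that increase the scalar curvature. Some Ricci curvature must therefore enter the assumptions.

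We normalize the holomorphic sectional curvature to be $-4$, so that $\ric_{g_0}=-2(m+1)g_0$, and we let $r$ be the distance to a point of $\CH$. A smooth, complete, connected Riemannian manifold $(M^{2m},g)$ will be called \emph{asymptotically complex hyperbolic of order $\tau>0$} if:
\begin{enumerate}
\item[(i)] the complement of a compact subset of $M$ is diffeomorphic to the exterior of a ball in $\CH$;
\item[(ii)] in this chart, $h:=g-g_0$ is such that $e^{\tau r}h$ is bounded in $C^{2,\sigma}$, for some $\sigma\in(0,1)$.
\end{enumerate}
The chart is fixed throughout. Let $t$ be a Busemann function of $\CH$, with the sign that makes it convex. We set
\[
u_0=e^{2t},\qquad \nu=\nabla t,\qquad \eta=J\nu,\qquad K=u_0\,(g_0+\eta\otimes\eta).
\]
The \emph{mass} associated with $u_0$ is
\[
\mu_g(u_0)=\lim_{R\to\infty}\int_{\{r=R\}}\sca{\UU(h),\partial_r},
\]
where, all operations being those of $g_0$,
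\[
\UU(h)_c=K_{ab}\nabla_ah_{bc}-h_{ab}\nabla_aK_{bc}
-\tfrac12\big(K_{ab}\nabla_ch_{ab}-h_{ab}\nabla_cK_{ab}+K_{bc}\nabla_b\tr h\big).
\]

\begin{mainthm}\label{A}
Let $(M^{2m},g)$, $m\ge2$, be a spin asymptotically complex hyperbolic manifold of order $\tau>m+1$. Assume that, for every unit vector $v$,
\begin{equation}\label{curv}
\scal_g+\ric_g(v,v)\ge-2(m+1)(2m+1).
\end{equation}
Then $\mu_g(u_0)$ exists in $[0,+\infty]$ for every $u_0$. If it vanishes for one $u_0$, then $(M,g)$ is isometric to $\CH$.
\end{mainthm}

Condition \eqref{curv} is an equality on $\CH$ and follows from $\ric_g\ge-2(m+1)g$. The mass vanishes when $\tau>2m+2$, which is the decay rate assumed in \cite{BH}. We thus obtain a Riemannian counterpart of the rigidity theorems of \cite{Her,BH}.

\begin{cor*}
A spin asymptotically complex hyperbolic manifold of order $\tau>2m+2$ with $\ric_g\ge-2(m+1)g$ is isometric to $\CH$.
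\end{cor*}

The Einstein equation only guarantees the orders $\tau<2m$, so this does not settle the uniqueness question. A second argument does, in large dimensions.

\begin{mainthm}\label{B}
There is an integer $m_0$ with the following property. Let $(M^{2m},g)$, $m\ge m_0$, be a spin asymptotically complex hyperbolic manifold of order $\tau>0$. Assume that either
\begin{enumerate}
\item[(a)] $g$ is Einstein, or
\item[(b)] $\ric_g\ge-2(m+1)g$, $\tau>m+1$ and $e^{2r}\big(\scal_g+4m(m+1)\big)$ is integrable at infinity.
\end{enumerate}
Then $(M,g)$ is isometric to $\CH$.
\end{mainthm}

In particular, Rollin's theorem holds on the ball of $\mathbb C^m$ for all $m\ge m_0$. The constant $m_0$ is effective, but we have not computed it. We do not prove Theorem \ref{B} for small $m$, and both theorems use the spin assumption. Note also that \eqref{curv} is stronger than the scalar curvature bound which suffices for K\"ahler metrics in \cite{MM}.

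Let us describe the method. The modified Dirac operator of \cite{Her,MM} makes sense on any spin manifold. A spinor $\psi$ in its kernel carries a divergence-free vector field $X$, quadratic in $\psi$, which equals $u_0\eta$ in the model. We add the Bochner formula for $X$, with weight $|\psi|^{-2}$, to the Lichnerowicz formula for $\psi$. The twisting of the distribution $X^\perp$, which is governed by $J$ in the K\"ahler case, cancels in the sum, and what remains can be made nonnegative. For Theorem \ref{B}, we combine these formulas with two further ones, so that the flux at infinity is that of the Einstein tensor. The nonlinear errors are then absorbed by a Hardy inequality with constant of order $m^2$, which comes from the Dirac equation itself.

Several ingredients are borrowed. Bochner formulas for one-forms were used in positive mass theorems in \cite{Bar,Min}. A Dirac operator whose potential depends on the chirality appears in \cite{BH}. The definition of the mass follows the scheme of \cite{Mic}, and the use of the Einstein tensor at infinity is as in \cite{Her2}.

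Section 1 introduces the spinors and Section 2 the divergence identities. Section 3 contains the proof of Theorem \ref{A} in odd complex dimensions, and Section 4 supplies the estimate needed in even dimensions. Theorem \ref{B} is proved in Section 5, with the help of a decay estimate given in the appendix.

\section{Spinors without a complex structure.}

We write
\[
n=2m,\qquad k=m-1,\qquad\kappa=m+1,\qquad \RR=\ric_g+2\kappa g.
\]
Indices refer to orthonormal frames and repeated indices are summed. A dot between two tensors denotes their full contraction, and $\Delta=\nabla_a\nabla_a$.

\subsection{The Dirac equation.}

Our spinors are sections of the spinor bundle tensored with a trivial flat Hermitian bundle. We denote by $(\cdot,\cdot)$ the \emph{real part} of the Hermitian product. Clifford multiplication is taken self-adjoint, with $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. Thus $D=\gamma_a\nabla_a$ is formally skew-adjoint and $D^2=\Delta-\frac14\scal$. Let $\gamma_0$ be the chirality operator, whose sign is fixed below, and let
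\[
I=i\gamma_0,\qquad \Gamma_a=I\gamma_a.
\]
The $\Gamma_a$ are self-adjoint, $\Gamma_a\Gamma_b=\gamma_a\gamma_b$, and $\gamma_a\Gamma_b=\Gamma_b\gamma_a-2\delta_{ab}I$. With a spinor $\psi$ we associate
\begin{gather*}
u=|\psi|^2,\qquad w=u^{-1}(\gamma_0\psi,\psi),\qquad j_a=(\gamma_a\psi,\psi),\qquad X_a=(\Gamma_a\psi,\psi),\\
\Omega_{ab}=(\gamma_a\psi,\Gamma_b\psi),\qquad \Sigma_{ab}=(i\gamma_a\gamma_b\psi,\psi),\\
\theta_a=(\nabla_a\psi,i\psi),\qquad \TT_{ab}=(\nabla_a\psi,i\gamma_b\psi)+(\nabla_b\psi,i\gamma_a\psi).
\end{gather*}
The tensors $\Omega$ and $\Sigma$ are skew-symmetric, $\TT$ is the energy-momentum tensor \cite{BG}, and $|j|,|X|\le u$. We put $\hat X=X/u$, $\hat\Sigma=\Sigma/u$ and $\Theta_{ab}=\nabla_a\hat X_b-\nabla_b\hat X_a$.

Fix $\varepsilon\in\frac k2+\mathbb Z$ with $0\le\varepsilon\le\frac k2$. We study the equation
\begin{equation}\label{dirac}
E:=D\psi-(\kappa+\varepsilon\gamma_0)\psi=0.
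\end{equation}

\begin{lem}\label{ident}
Let $\Lambda=2\kappa+2\varepsilon w$. Every solution of \eqref{dirac} satisfies
\begin{gather*}
\Div j=\Lambda u,\qquad \Div X=0,\qquad 2\Delta u=4|\nabla\psi|^2+(4\kappa-4\varepsilon^2+\tr\RR)u,\\
\nabla_a\Omega_{ab}=2\kappa X_b+2(\nabla_b\psi,I\psi),\qquad
\nabla_a\Sigma_{ba}=2\theta_b-2\varepsilon X_b,\\
\nabla_a\TT_{ab}=2\big(\nabla_b\psi,(\kappa i+\varepsilon I)\psi\big).
\end{gather*}
\end{lem}

\begin{proof}
The formulas for $j,X,\Omega,\Sigma$ follow from the commutation rules. For any spinor,
\begin{align}
D^2\psi&=(\kappa^2-\varepsilon^2)\psi+(D+\kappa-\varepsilon\gamma_0)E,\label{square}\\
\nabla_a\TT_{ab}&=\nabla_b(D\psi,i\psi)+2(\nabla_b\psi,iD\psi)+(D^2\psi,i\gamma_b\psi).\label{divT}
\end{align}
In \eqref{divT}, the curvature terms are combinations of the $(\gamma_c\psi,i\psi)$, which vanish. These two equations give the formulas for $u$ and $\TT$.
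\end{proof}

\subsection{The model case.}

View $\CH$ as the solvable group that fixes the center of the horospheres of $t$. It has a left-invariant frame $(\nu,\eta,e_l)$, where the index $l$ runs over a unitary basis of $\{\nu,\eta\}^\perp\cong\mathbb C^k$ and its image under $J$. With $\omega_{ll'}=\sca{Je_l,e_{l'}}$, this frame is parallel along $\nu$ and
\begin{gather*}
\nabla_l\nu=e_l,\qquad\nabla_l\eta=\nabla_\eta e_l=Je_l,\qquad \nabla_le_{l'}=-\delta_{ll'}\nu-\omega_{ll'}\eta,\\
\nabla_\eta\nu=2\eta,\qquad\nabla_\eta\eta=-2\nu.
\end{gather*}

Let $\mathbb S$ be the spinor module. On the eigenspace where $\frac14\gamma_{Jl}\gamma_l=-i\varepsilon$, the operator $\gamma_\nu\Gamma_\eta$ is a constant sign, since it is the chirality of $\mathbb C^k$ up to sign. We choose $\gamma_0$ so that this sign is $+1$, and we let $\mathcal S$ be the part of this eigenspace where $\gamma_\nu=1$. It is an irreducible $\mathfrak u(k)$-module, which occurs exactly twice in $\mathbb S$, as $\mathcal S$ and $\gamma_0\mathcal S$.

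From now on the auxiliary trivial bundle has fiber $\mathcal S^*$. Let $\hat\psi_0\in\mathbb S\otimes\mathcal S^*$ be the inclusion map, scaled to unit length. Then $\gamma_\nu\hat\psi_0=\Gamma_\eta\hat\psi_0=\hat\psi_0$. The vectors fixed by the diagonal action of $\mathfrak u(k)$ form the real span of
\begin{equation}\label{invariants}
\hat\psi_0,\quad i\hat\psi_0,\quad\gamma_0\hat\psi_0,\quad I\hat\psi_0=\gamma_\nu\gamma_\eta\hat\psi_0.
\end{equation}

Our model spinor is $\psi_0=e^t\hat\psi_0$. The spin connection acts on constant spinors by $\nabla_a=\frac14\gamma(\nabla_ae_b)\gamma_b$, so
\begin{equation}\label{model}
\nabla_\nu\psi_0=\psi_0,\qquad\nabla_\eta\psi_0=-(I+i\varepsilon)\psi_0,\qquad
\nabla_l\psi_0=\tfrac12(\gamma_l+\Gamma_{Jl})\psi_0.
\end{equation}
It follows that $\psi_0$ solves \eqref{dirac}. For $\varepsilon=0$, its components are K\"ahlerian Killing spinors. We write $\nabla\psi_0=e^t\,\Xi$, so that $|\Xi|^2=\kappa+\varepsilon^2$, and we call $(\hat\psi_0,\Xi)$ the \emph{model jet}. The spinor $\psi_0$ has $u=u_0$ and, at the model jet,
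\begin{equation}\label{values}
\begin{gathered}
w=0,\quad j=\nu,\quad X=\eta,\quad\Omega=\nu\wedge\eta,\quad\Sigma=-\tfrac{2\varepsilon}k\omega,\quad\theta=-\varepsilon\eta,\\
\nabla u=2\nu,\quad\nabla j=g_0+\nu\otimes\nu+\eta\otimes\eta,\quad\nabla X=\omega+2\nu\wedge\eta,\\
\Theta=2\omega+2\nu\wedge\eta,\quad\TT=-\varepsilon(\nu\otimes\eta+\eta\otimes\nu).
\end{gathered}
\end{equation}
Here $\nu\wedge\eta=\nu\otimes\eta-\eta\otimes\nu$, and the value of $\Sigma$ follows from $\mathfrak u(k)$-invariance.

\subsection{Recognizing the model.}

A single spinor will be enough for rigidity.

\begin{lem}\label{rigid}
Let $\psi\not\equiv0$ be a smooth spinor on an asymptotically complex hyperbolic manifold. Assume that, wherever $u>0$, the fields $\nu=j/u$ and $\eta=X/u$ are orthonormal and
\[
\nabla u=2u\nu,\qquad\nabla\nu=g-\nu\otimes\nu+\eta\otimes\eta,\qquad\nabla_\nu\eta=0.
\]
Then $(M,g)$ is isometric to $\CH$.
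\end{lem}

\begin{proof}
The function $t=\frac12\log u$ has unit gradient, so $u$ never vanishes. The flow of $\nu$ identifies $M$ with $\mathbb R\times\{t=0\}$, and the hypotheses give
\[
g=dt^2+e^{4t}\bar\eta^2+e^{2t}\bar g,
\]
with $\bar\eta$ and $\bar g$ independent of $t$. Transport an adapted frame from $\{t=0\}$ by the flow and normalize it. Its structure functions, hence the components of the curvature, are polynomials in $e^{-t}$ along each flow line. The curvature of $M$ is bounded, so these polynomials are constant. Letting $t\to+\infty$, we see that the curvature tensor at every point is isometric to that of $\CH$.

We now argue as in \cite{TV}. The metric is Einstein, so $\frac12\Delta|\Rm|^2-|\nabla\Rm|^2$ is an invariant cubic polynomial in $\Rm$. This polynomial vanishes, as it does on $\CH$. Hence $\nabla\Rm=0$ and $M$ is covered by $\CH$. The end of $M$ is simply connected, so each sheet of the covering gives an end of $\CH$. There is thus only one sheet.
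\end{proof}

\section{Four vector fields.}

\subsection{Their divergences.}

Let $\lambda=4\varepsilon/m$ and
\begin{align*}
W_1&=2\nabla u-4j+\lambda\big(\TT(\hat X)+(\varepsilon+w)j\big),\\
W_2&=u^{-1}\nabla_XX+2j,\\
W_3&=u^{-1}\nabla_jj-2(1+\varepsilon w)j,\\
(W_4)_a&=\big(\tfrac12\hat\Sigma\cdot\Theta+4\varepsilon+2w\big)j_a+\hat\Sigma_{ac}(2X_c-j_b\Theta_{bc}).
\end{align*}
By \eqref{values}, these fields vanish in the model. Each has the form
\begin{equation}\label{shape}
\mathcal A(\psi)\nabla\psi+\mathcal B(\psi),
\end{equation}
with $\mathcal A$ and $\mathcal B$ smooth away from $0$ and homogeneous of degrees one and two. Extended by zero, they are locally Lipschitz, and their divergences vanish almost everywhere on $\{\psi=0\}$. The zeros of $\psi$ therefore play no role in the divergence theorem.

We define scale-invariant functions $F_1,\dots,F_4$ of the jet $(\psi,\nabla\psi)$ by their values when $u=1$:
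\begin{align*}
F_1&=4|\nabla\psi|^2+4\kappa-4\varepsilon^2-4\Lambda+\lambda\KK,\\
F_2&=\nabla_aX_b\nabla_bX_a-\sca{\nabla_XX,\nabla u}-2\kappa|X|^2+2\Lambda,\\
F_3&=\nabla_aj_b\nabla_bj_a-\sca{\nabla_jj,\nabla u}-2\kappa|j|^2+\Lambda(\nabla_ju-2-2\varepsilon w),\\
F_4&=\Lambda\big(\tfrac12\Sigma\cdot\Theta+4\varepsilon+2w\big)+2\nabla_jw+\tfrac12\Theta\cdot\nabla_j\hat\Sigma+\Sigma\cdot\Theta\\
&\qquad+\Theta_{bc}\Sigma_{ca}(\nabla_aj_b-j_b\nabla_au)+2(j_b\Theta_{bc}-2X_c)(\theta_c-\varepsilon X_c),
\end{align*}
where
\[
\KK=2\big(\nabla_X\psi,(\kappa i+\varepsilon I)\psi\big)+\TT\cdot\nabla\hat X+(\varepsilon+w)\Lambda+\nabla_jw.
\]

\begin{lem}\label{divs}
Every solution of \eqref{dirac} satisfies
\begin{align*}
\Div W_1&=uF_1+u\tr\RR,&\Div W_2&=uF_2+u^{-1}\RR(X,X),\\
\Div W_3&=uF_3+u^{-1}\RR(j,j),&\Div W_4&=uF_4.
\end{align*}
\end{lem}

\begin{proof}
Use Lemma \ref{ident} and the Bochner formula
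\[
\Div(\nabla_VV)=\ric(V,V)+\nabla_aV_b\nabla_bV_a+\nabla_V\Div V.
\]
The terms of $W_4$ containing $\Theta$ add up to $\frac12(j\wedge\hat\Sigma)_{abc}\Theta_{bc}$. Since $\Theta$ is closed, none of its derivatives appears in the divergence.
\end{proof}

We will use two combinations, the second one when $\varepsilon>0$:
\[
W=W_1+W_2,\qquad W'=W_1-\frac1m(W_2+W_3)+\frac k{2m\varepsilon}W_4.
\]
Let $F$ and $F'$ be the same combinations of the $F_i$. In the model, the tensors paired with $\RR$ in $\Div W$ and $\Div W'$ are respectively $K$ and
\[
K'=u_0\Big(g_0-\frac1m(\nu\otimes\nu+\eta\otimes\eta)\Big)=\frac1{2m}\big(2\kappa u_0g_0-\hess u_0\big).
\]

\subsection{The first variation.}

The coefficients above are dictated by the next lemma. Let $E_0=u^{-1}(E,\psi)$.

\begin{lem}\label{critical}
The functions $F-4E_0$ and $F'-4E_0$ vanish at the model jet, together with their differentials.
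\end{lem}

\begin{proof}
The values vanish by Lemma \ref{divs}. Let us first vary $\nabla\psi$ arbitrarily, and $\psi$ along the circle
\begin{equation}\label{circle}
\psi=\cos\vartheta\,\hat\psi_0+\sin\vartheta\,\gamma_0\hat\psi_0.
\end{equation}
There $\gamma_\nu\psi=\Gamma_\eta\psi$, $w=\sin2\vartheta$, $j=\cos2\vartheta\,\nu$, $X=\cos2\vartheta\,\eta$ and $\Sigma=-\frac{2\varepsilon}k\omega-w\,\nu\wedge\eta$. Put
\[
U=\nabla_\nu u,\quad B=\nabla_\nu w,\quad q=\nabla_\eta X_\nu,\quad H=\nabla_lj_l,\quad A=\omega\cdot\nabla X.
\]
The following relations hold to first order:
\begin{gather*}
\nabla_\nu X_\eta=\nabla_\nu j_\nu=U,\qquad\nabla_\eta j_\eta=\Theta_{\nu\eta}=-q,\qquad2(\nabla_\eta\psi,I\psi)=q-2\varepsilon w,\\
\TT_{\nu\eta}=\theta_\eta+w+\tfrac12B,\qquad\nabla_\nu\hat\Sigma_{\nu\eta}=-B,\qquad\omega\cdot\nabla_\nu\hat\Sigma=0.
\end{gather*}
Denote first variations by an upper dot. From these relations, \eqref{model} and \eqref{values}, the variation of $4|\nabla\psi|^2$ is
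\[
4\dot U-4\dot q+2\dot H+2\dot A-8\varepsilon(\dot\theta_\eta+\dot w),
\]
that of $\TT\cdot\nabla\hat X$ is $-2(\dot\theta_\eta+\dot w)-\dot B-\varepsilon\dot q$, and so $\dot\KK=2m(\dot\theta_\eta+\dot w)$. In $F_4$, the variations of the last three terms are
\[
-\tfrac{4\varepsilon}k\dot A-4\dot w,\qquad\tfrac{4\varepsilon}k(\dot A+\dot H)+4\dot w,\qquad4\varepsilon\dot q,
\]
while those of the second and third terms cancel. Finally, $\Div j=(\Lambda+2E_0)u$ gives $\dot U-\dot q+\dot H=2\varepsilon\dot w+2\dot E_0$. We obtain
\begin{align*}
\dot F_1&=4\dot U-4\dot q+2\dot H+2\dot A-8\varepsilon\dot w=2(\dot A-\dot H)+8\dot E_0,\\
\dot F_2&=-2\dot U+2\dot q-2\dot A+4\varepsilon\dot w=-2(\dot A-\dot H)-4\dot E_0,\\
\dot F_3&=2\kappa(\dot U-2\varepsilon\dot w)-4\dot q+2\dot H=2k\dot q-2m\dot H+4\kappa\dot E_0,\\
\dot F_4&=-\tfrac{4\varepsilon}k(\kappa\dot A-\dot H-k\dot q).
\end{align*}
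Hence $\dot F=\dot F'=4\dot E_0$ for these variations.

Each of the two differentials is thus a linear form in $\dot\psi$ alone, and it vanishes on $\gamma_0\hat\psi_0$. Our functions are invariant under dilations and under $\mathrm{Spin}(n)\times U(\mathcal S^*)$. So this form vanishes on the other three vectors of \eqref{invariants}, and it is $\mathfrak u(k)$-invariant. It is therefore zero.
\end{proof}

We now let the metric vary too. Spinors for $g$ and $g_0$ are identified through the positive symmetric endomorphism that maps $g_0$-orthonormal frames to $g$-orthonormal frames \cite{BG}. Let $\LL h$, $\dot W$, $\dot W'$ and $\dot E$ be the linearizations of $\RR$, $W$, $W'$ and $E$ at $(g_0,\psi_0)$, in an arbitrary direction $(h,\dot\psi)$.

\begin{lem}\label{linear}
There are bundle maps $C,C'$, of norm $O(|\psi_0|)$, such that
\[
\Div(\dot W+C\dot E)=K\cdot\LL h,\qquad\Div(\dot W'+C'\dot E)=K'\cdot\LL h.
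\]
\end{lem}

\begin{proof}
When $E\neq0$, the identities of Lemma \ref{divs} acquire extra terms, linear in $E$ and $\nabla E$. We linearize them and integrate by parts, so that $\dot E$ is no longer differentiated; this produces $C$ and $C'$. Put $\mathfrak a=(\dot E,\psi_0)$ and $\mathfrak b=(\dot E,\gamma_0\psi_0)$. Modulo these divergences, the extra terms are as follows.

The field $j$ gives $2\mathfrak a$. By \eqref{square}, the field $2\nabla u$ gives $-8\varepsilon\mathfrak b$. Since $\Div\eta=0$ and $\Div\nu=2m$, the fields $u^{-1}\nabla_XX$ and $u^{-1}\nabla_jj$ give $0$ and $-4m\mathfrak a$. By \eqref{square}, \eqref{divT} and $i\gamma_\eta\psi_0=\gamma_0\psi_0$, the field $\TT(\hat X)$ gives
\[
2(\nabla_\eta\psi_0,i\dot E)+\big(\dot E,(-D+\kappa-\varepsilon\gamma_0)\gamma_0\psi_0\big)=2m\mathfrak b-2\varepsilon\mathfrak a.
\]
The fields $wj$ and $W_4$ give nothing, because the coefficients of $\Div j$ and $\Div\Sigma$ in their divergences vanish in the model.

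So $W_1,W_2,W_3,W_4$ give $-8\mathfrak a$, $4\mathfrak a$, $-4\kappa\mathfrak a$, $0$. For both $W$ and $W'$ the total is $-4\mathfrak a=-4u_0\dot E_0$. By Lemma \ref{critical}, it cancels $u_0\dot F$, respectively $u_0\dot F'$.
\end{proof}

Integrating the first identity for compactly supported $h$, we get $\LL^*K=0$. Moreover $\Div K=0$. Two integrations by parts in the usual formula for the linearized Ricci tensor then give
\begin{equation}\label{divU}
\Div\UU(h)=K\cdot\LL h.
\end{equation}
For $K'$, we use the linearized Bianchi identity and $\Delta u_0=4\kappa u_0$:
\begin{equation}\label{divU'}
\Div\UU'(h)=K'\cdot\LL h,\qquad\UU'(h):=-\frac1{2m}\Big(\LL h-\frac12(\tr\LL h)g_0\Big)(\nabla u_0).
\end{equation}

\section{The mass.}

In this section, $(M,g)$ is spin and asymptotically complex hyperbolic of order $\tau>m+1$. We orient $M$ by its chart. The end is simply connected, so its spin structure is that of the model. Since $u_0=O(e^{2r})$ and large spheres have area $O(e^{2mr})$, the function $u_0e^{-2\tau r}$ is integrable.

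\subsection{The flux at infinity.}

Cut $\psi_0$ off so that it is defined on $M$.

\begin{lem}\label{exist}
There is a smooth solution $\psi=\psi_0+\psi_{err}\not\equiv0$ of \eqref{dirac} with $\psi_{err}\in H^1$.
\end{lem}

\begin{proof}
The spinor $(D-\kappa-\varepsilon\gamma_0)\psi_0$ is $O(e^{-\tau r}|\psi_0|)$, hence in $L^2$. On a complete manifold, the closure of $D$ is skew-adjoint. Since $\kappa+\varepsilon\gamma_0\ge\kappa-\varepsilon>0$, the operator $D-\kappa-\varepsilon\gamma_0$ is invertible from its domain to $L^2$. This domain is $H^1$, because the scalar curvature is bounded. Finally $\psi\not\equiv0$, since $\psi_0\notin L^2$.
\end{proof}

Where $\psi\ne0$, let $\rho$ be the distance in $\mathbb S\otimes\mathcal S^*$ from $\psi/|\psi|$ to the orbit $\mathrm{Spin}(n)\hat\psi_0$. It does not depend on the frame.

\begin{prop}\label{flux}
Let $V$ be a vector field with $|V|=O(u\rho^2)$. The flux of $W+V$ through $\{r=R\}$ differs from that of $\UU(h)$ by an integrable function of $R$. The same holds for $W'+V$ and $\UU'(h)$.
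\end{prop}

\begin{proof}
The function
\[
\mathfrak e=|\psi_{err}|^2+|\nabla\psi_{err}|^2+u_0(|h|^2+|\nabla h|^2)
\]
is integrable on the end. Linearize in the direction $(h,\psi_{err})$. We claim that $W-\dot W=O(\mathfrak e)$. Where $|\psi_{err}|\le\frac12|\psi_0|$, this is Taylor's formula applied to \eqref{shape}, using $|\nabla\psi_0|=O(|\psi_0|)$. Elsewhere, $W$ and $\dot W$ are both $O(\mathfrak e)$.

Since $E=0$, we also have $C\dot E=O(\mathfrak e)$. Next, $u\rho^2\le4|\psi_{err}|^2$, and replacing $g$ by $g_0$ in the definition of the flux costs $O(|h||W|)=O(\mathfrak e)$. It remains to see that $\dot W+C\dot E-\UU(h)$ has zero flux. Extend $h$ and $\psi_{err}$ smoothly to the ball of $\CH$. By Lemma \ref{linear} and \eqref{divU}, this field is then divergence-free on the whole ball. The proof for $W'$ is the same, with \eqref{divU'}.
\end{proof}

\subsection{A pointwise inequality.}\label{pointwise}

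Until the end of Section 4, we take $\varepsilon=0$ if $m$ is odd and $\varepsilon=\frac12$ if $m$ is even. We correct $W$ by
\[
V=\alpha(1-|\hat X|^2)j+2\beta\big(\Omega(\cdot,\hat X)-j\big),\qquad
(\alpha,\beta)=\begin{cases}(2,\frac12)&\text{if }m\ge3,\\(1,0)&\text{if }m=2.\end{cases}
\]
Our goal is to show that $G:=F+u^{-1}\Div V$ is nonnegative for every solution of \eqref{dirac}.

We work at a point where, after scaling, $u=1$. Choose a frame with $X=xe_1$, $0\le x\le1$. Until the end of Section 4, the indices $b,c$ run from $2$ to $n$. Define
\begin{gather*}
p_b=j_b,\qquad v_b=\Omega_{b1},\qquad q_b=\nabla_1X_b,\qquad Y=xq,\\
\phi=\Gamma_1\psi,\quad\chi=\phi-x\psi,\quad\psi^*=i\gamma_1\psi=\gamma_0\phi,\quad\varpi=\gamma_0\psi-w\psi,\quad\pi=\psi-\gamma_p\psi,
\end{gather*}
where $\gamma_p=p_b\gamma_b$. The deviation from the model is measured by
\[
s=|\chi|,\qquad z=s^2=1-x^2,\qquad y=|\pi|=\sqrt{1-|p|^2}.
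\]
The families $(\Gamma_b\psi)$ and $(i\gamma_b\psi)$ are each orthonormal, and both are orthogonal to $\psi,\phi,\gamma_0\psi,\psi^*$. We also have
\begin{gather*}
(\Gamma_b\psi,i\psi)=0,\quad(\Gamma_b\psi,I\psi)=p_b,\quad(\Gamma_b\psi,I\phi)=v_b,\quad(\Gamma_b\psi,i\gamma_c\psi)=-w\delta_{bc},\\
(\Gamma_c\psi,\gamma_b\phi)=0\quad\text{for }b\ne c.
\end{gather*}
Let $\Pi$ be the projection onto the orthogonal complement of the $\Gamma_b\psi$. We claim that
\begin{equation}\label{small}
|w|\le\min(s,y),\qquad|j_1|\le sy,\qquad v=xp+zf\quad\text{with }|f|\le1.
\end{equation}
Indeed, $w=-(\chi,\psi^*)=(\gamma_0\psi,\pi)$ and $j_1=(I\pi,\chi)$. For the last point, let $\psi^\pm=\frac12(\psi\pm\phi)$ and $p^\pm_b=(\gamma_b\psi^\pm,\psi^\pm)$. Then $|p^\pm|\le\frac12(1\pm x)$ and $v-xp=(1-x)p^+-(1+x)p^-$. Since $s,y=O(\rho)$, it follows from \eqref{small} that $V=O(u\rho^2)$.

Let $S$ and $A$ be the symmetric and skew-symmetric parts of $(\nabla_bX_c)$. Define spinors $\zeta=\Pi\zeta$ and $\xi_b$ by
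\begin{equation}\label{decomp}
2\nabla_1\psi=\zeta+q_b\Gamma_b\psi,\qquad2\nabla_b\psi=\xi_b-q_b\big(\phi-\tfrac x2\psi\big)+A_{bc}\Gamma_c\psi.
\end{equation}
The matrix $A$ is the twisting of $X^\perp$. It does not appear in the following formula.

\begin{lem}\label{formula}
We have $G=G^0-4\varepsilon^2-4\varepsilon w+2\alpha\varepsilon zw+\lambda\KK$, where
\begin{align*}
G^0&=\QQ+2\kappa(x^2+\alpha z)-2(\xi_b,\xi^0_b)+\sca{Y,(4-3\beta+2\alpha z)p+(3\beta-1)xv}+2(\zeta,L),\\
\QQ&=|\xi|^2+|S|^2+\tfrac34|Y|^2+|\zeta|^2+(\zeta,\phi)(\zeta,\chi),\\
\xi^0_b&=\gamma_b\big((1-\beta)x\phi+\beta\psi\big)+(\alpha xp_b-\beta v_b)\chi,\qquad
L=\Pi I(x\psi+\beta\phi)-\alpha xj_1\chi.
\end{align*}
\end{lem}

\begin{proof}
Note that $\nabla_aX_1=(2\nabla_a\psi,\phi)$, $\nabla_au=(2\nabla_a\psi,\psi)$ and $|\phi-\frac x2\psi|^2=1-\frac34x^2$. Hence $4|\nabla\psi|^2$ and the first two terms of $F_2$ add up to $\QQ$, the terms $\pm|A|^2$ cancelling each other. This gives
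\[
F=\QQ-2\kappa x^2-4\varepsilon^2-4\varepsilon w+\lambda\KK.
\]
Put $R_b=\nabla_b\hat X_1=(\xi_b,\chi)-zq_b$. By Lemma \ref{ident},
\begin{align*}
\Div\big((1-|\hat X|^2)j\big)&=z\Lambda-2x\sca{p,R}-2xj_1(\zeta,\chi),\\
\Div\big(\Omega(\cdot,\hat X)\big)&=2\kappa x^2+x(\zeta,I\psi)+\sca{p,Y}+A\cdot\Omega+\sca{v,R-q}.
\end{align*}
Pairing \eqref{dirac} with $2\psi$ and with $2\phi$, we get
\begin{align*}
\Lambda&=(\xi_b,\gamma_b\psi)-\sca{q,2v-\tfrac x2p}-(\zeta,I\phi)+A\cdot\Omega,\\
0&=2\kappa x-(\xi_b,\gamma_b\phi)+\sca{q,2p-\tfrac x2v}+(\zeta,I\psi).
\end{align*}
Use the first relation to eliminate $A\cdot\Omega$, and add $2(1-\beta)x$ times the second one to $G$.
\end{proof}

\begin{prop}\label{key}
Every solution of \eqref{dirac} satisfies $G\ge0$. Equality at a point forces
\begin{equation}\label{equality}
s=y=0,\qquad S=0,\qquad\xi_b=\gamma_b\psi,\qquad q=-2p,\qquad\zeta=-2\varepsilon i\psi.
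\end{equation}
\end{prop}

\begin{proof}[Proof when $m$ is odd]
Here $G=G^0$. We regard it as a quadratic polynomial in independent variables $(\xi,S,Y,\zeta)$, and expand it at the point
\begin{equation}\label{base}
\xi=\xi^0,\qquad S=0,\qquad Y=Y^0:=-\big(2+\tfrac73z\big)p-\tfrac13xzf,\qquad\zeta=-L.
\end{equation}
With $(\alpha,\beta)=(2,\frac12)$, we compute
\begin{align*}
|\xi^0|^2&=(n-1)\big(1-\tfrac34z\big)+z\big(4x^2|p|^2-\tfrac14|v|^2\big),\\
|L|^2&=\tfrac94-2z-\big|xp+\tfrac12v\big|^2-(6-4z)x^2j_1^2,\\
(L,\phi)&=(1-2z)xj_1,\qquad(L,\chi)=\big(\tfrac32-2z\big)xj_1.
\end{align*}
The value of $G^0$ at \eqref{base} is $2\kappa(1+z)-|\xi^0|^2-\frac34|Y^0|^2-|L|^2+(L,\phi)(L,\chi)$. Substituting $v=xp+zf$ turns it into
\begin{multline*}
\Big(\frac34+13z+\frac{z^2}3\Big)y^2+z\Big(\frac{7n-39}4-\frac z3+\Big(\frac12-\frac{2z}3\Big)x\sca{p,f}\Big)\\
+\frac{1+2z}6z^2|f|^2+\Big(\frac{15}2-9z+4z^2\Big)x^2j_1^2.
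\end{multline*}
Since $\frac z3+|\frac12-\frac{2z}3|\le\frac12$ on $[0,1]$, this is at least
\begin{equation}\label{value}
\Big(\frac34+13s^2\Big)y^2+\frac{7n-41}4s^2.
\end{equation}
The gradient of $G^0$ at \eqref{base} has only a $\zeta$-component, equal to $-(L,\phi)\chi-(L,\chi)\phi$. Its norm is at most
\begin{equation}\label{grad}
\big(|1-2z|s+|\tfrac32-2z|\big)|j_1|\le\tfrac{13}8sy.
\end{equation}
Finally $(\zeta,\phi)(\zeta,\chi)=(\zeta,\chi)^2+x(\zeta,\chi)(\zeta,\psi)\ge-\frac14|\zeta|^2$, so $\QQ$ is at least $\frac34$ times the squared norm. As $n\ge6$, we conclude that $G\ge\frac34y^2+\frac14s^2$.

If $G=0$, then $s=y=0$. The value and the gradient at \eqref{base} then vanish, so the variables are given by \eqref{base}. This is \eqref{equality}.
\end{proof}

The even case is treated in Section 4. The bounds \eqref{value} and \eqref{grad} on $G^0$ hold for all $m\ge3$.

\subsection{The positive mass theorem.}

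\begin{proof}[Proof of Theorem \ref{A}]
Condition \eqref{curv} says that $(\tr\RR)g+\RR\ge0$. Taking the trace gives $\tr\RR\ge0$. On the end, $\RR=O(e^{-\tau r})$ and $\LL h=\RR+O(e^{-2\tau r})$. By \eqref{divU}, $\Div\UU(h)$ is thus bounded below by an integrable function. So $\mu_g(u_0)$ exists in $(-\infty,+\infty]$.

Let $\psi$ be given by Lemma \ref{exist}. By Proposition \ref{flux}, the fluxes of $W+V$ and $\UU(h)$ have the same limit along some sequence of spheres. Therefore
\[
\mu_g(u_0)=\int_M u\,\Big(G+\tr\RR+\RR(\hat X,\hat X)\Big).
\]
Here $G\ge0$ by Proposition \ref{key}, and $\tr\RR+\RR(\hat X,\hat X)\ge0$ because $|\hat X|\le1$.

Assume that $\mu_g(u_0)=0$. Then \eqref{equality} holds wherever $\psi\ne0$. So $\nu=j/u$ and $\eta=X/u$ are orthonormal, $\gamma_\nu\psi=\Gamma_\eta\psi=\psi$ and $\Omega=u\,\nu\wedge\eta$. Formula \eqref{decomp} becomes
\[
\nabla_\eta\psi=-(I+i\varepsilon)\psi,\qquad2\nabla_b\psi=\gamma_b\psi+\nu_b\psi+A_{bc}\Gamma_c\psi.
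\]
Equation \eqref{dirac} now reads $A_{bc}\gamma_b\Gamma_c\psi=4\varepsilon\gamma_0\psi$. Its component in $\ker(\gamma_\nu-1)$ gives $A(\cdot,\nu)=0$. It follows that $\nabla u=2u\nu$, $\nabla j=u(g+\nu\otimes\nu+\eta\otimes\eta)$ and $\nabla_\nu\psi=\psi$. Lemma \ref{rigid} applies.
\end{proof}

\section{Even complex dimensions.}

We now prove Proposition \ref{key} for $\varepsilon=\frac12$, $\lambda=\frac2m$. We keep the notation of paragraph \ref{pointwise}.

\subsection{The additional terms.}

Set
\[
P_b=(\xi_b,\chi)+xY_b,\qquad P'_b=(\xi_b,\psi^*)+(\zeta,i\gamma_b\psi).
\]
By \eqref{decomp}, we have $\nabla_b\hat X_1+\nabla_1\hat X_b=P_b$ and $2\TT_{b1}=P'_b$, and then
\[
\NN:=\TT\cdot\nabla\hat X=S_{bc}(\xi_c,i\gamma_b\psi)+\tfrac12\sca{P,P'}+(\zeta,\chi)(\zeta,\psi^*).
\]
Using also $\nabla_aw=(2\nabla_a\psi,\varpi)$, we find $\lambda\KK=2x(\zeta,i\psi)+2+4w+\lambda\MM$, with
\[
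\MM=x(\zeta,i\psi)+\tfrac x2(\zeta,I\psi)+\big(\tfrac12+w\big)\big(2+w+\sca{p,Y}\big)+p_b(\xi_b,\varpi)+j_1(\zeta,\varpi)+\NN.
\]
The spinor $i\psi$ is orthogonal to $\phi$ and $\chi$, and $(i\psi,L)=xw$. So Lemma \ref{formula} becomes
\begin{equation}\label{even}
G=G^0(\xi,S,Y,\zeta+xi\psi)+z\big(1+(2+\alpha)w\big)+\lambda\MM.
\end{equation}

The quadratic part of \eqref{even} is $\QQ+\lambda\NN$. To estimate it, write $\xi=\xi'+\xi''$ and $\zeta=\zeta'+\zeta''$, where $\xi'_b$ and $\zeta'$ are the projections onto the span of the $i\gamma_c\psi$. Then
\begin{equation}\label{quad}
\begin{gathered}
|S_{bc}(\xi_c,i\gamma_b\psi)|\le|S||\xi'|,\qquad|P|^2\le|\xi''|^2+|Y|^2,\qquad|P'|\le|\xi''|+|\zeta'|,\\
(\zeta,\chi)(\zeta,\phi+\lambda\psi^*)=(\zeta,\chi)^2+(\zeta,\chi)(\zeta,x\psi+\lambda\psi^*)\ge-\tfrac{1+\lambda^2}4|\zeta''|^2.
\end{gathered}
\end{equation}

\subsection{The case $m\ge4$.}

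Here $\lambda\le\frac12$ and $n\ge8$. From \eqref{quad} and $|P||P'|\le|P|^2+\frac14|P'|^2$, we get
\begin{equation}\label{coercive}
\QQ+\lambda\NN\ge\tfrac12\big(|\xi|^2+|S|^2+|Y|^2\big)+\tfrac23|\zeta|^2.
\end{equation}
We expand \eqref{even} at $\xi=\xi^0$, $S=0$, $Y=Y^0$, $\zeta=-xi\psi-L$. At this point,
\begin{gather*}
P=-2xp+P'',\qquad P''=-\tfrac13xz(p+xf),\qquad P'=-(1+3w)xp,\\
(\zeta,i\psi)=-x(1+w),\qquad(\zeta,I\psi)=-xw-\tfrac32xy^2+\tfrac z2\sca{p,f}+2xj_1^2,\\
(\zeta,\varpi)=-\big(\tfrac12+2x^2\big)wj_1,\qquad(\zeta,\psi^*)=-(1+2w)xj_1,\qquad(\zeta,\chi)=-\big(\tfrac32-2z\big)xj_1,\\
p_b(\xi_b,\varpi)=\tfrac x2(\gamma_p\phi,\varpi)-\tfrac w2\big((1+3x^2)|p|^2-xz\sca{p,f}\big).
\end{gather*}
The value of $\MM$ is therefore
\begin{align*}
&\frac{7z-3}4y^2-z\Big(\frac{7-x^2}6|p|^2-\frac{1+2x^2}{12}x\sca{p,f}\Big)+\frac x2(\gamma_p\phi,\varpi)+wy^2+w^2\\
&\quad+wz\Big(\frac32y^2-\Big(\frac73-\frac{x^2}2\Big)|p|^2+\frac{1+3x^2}6x\sca{p,f}\Big)\\
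&\quad+j_1^2\Big(x^2\Big(\frac52-2z\Big)+w\Big(x^2(1-4z)-\frac12\Big)\Big).
\end{align*}
The last line is at least $-\frac74zy^2$. Moreover $(\gamma_p\phi,\varpi)=(\gamma_p\phi-\phi,\varpi-x\psi^*)$, where $|\gamma_p\phi-\phi|=y$ and $|\varpi-x\psi^*|^2=z-w^2$. With \eqref{small}, the value of $\MM$ is thus at least
\begin{equation}\label{valueM}
-\tfrac34y^2-\tfrac54s^2-\tfrac12sy-sy^2-\tfrac52s^2y.
\end{equation}

The gradient of $\MM$ at the same point has no $S$-component. Its components along $\xi_b$, $Y$ and $\zeta$ (the last one before projection by $\Pi$) are
\begin{gather*}
p_b\big(\varpi-x\psi^*-\tfrac x2(1+3w)\chi\big)+\tfrac12P''_b\psi^*,\qquad\big(\tfrac z2+w(1-\tfrac32x^2)\big)p,\\
xi\big(1+\tfrac12\gamma_0\big)\pi+\tfrac12P''_b\,i\gamma_b\psi+j_1\big(\varpi-x(\tfrac32-2z)\psi^*-x(1+2w)\chi\big).
\end{gather*}
We have $xs\le\frac12$, $|P''|\le\frac s3$, $|\varpi-x(\frac32-2z)\psi^*|\le\frac32$ and
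\[
\big|x\big(1+\tfrac12\gamma_0\big)\pi\big|^2=x^2\big(\tfrac54+w\big)y^2\le\tfrac{25}{16}y^2.
\]
So these three components are bounded by $\frac52s$, $\frac32s$ and $\frac54y+\frac16s+3sy$.

We now combine these bounds with \eqref{value}, \eqref{grad}, \eqref{coercive} and \eqref{valueM}, and complete the squares:
\begin{align*}
G&\ge\big(\tfrac34+13s^2\big)y^2+\tfrac{15}4s^2+s^2-4s^2y
-\tfrac12\big(\tfrac34y^2+\tfrac54s^2+\tfrac12sy+sy^2+\tfrac52s^2y\big)\\
&\qquad-\tfrac{17}{16}s^2-\tfrac38\big(\tfrac58y+\tfrac1{12}s+\tfrac{25}8sy\big)^2\\
&\ge0.225\,y^2+3s^2+9.3\,s^2y^2-0.3\,sy-2sy^2-5.5\,s^2y.
\end{align*}
Finally,
\[
0.3\,sy\le0.02\,y^2+1.125\,s^2,\quad2sy^2\le0.2\,y^2+5s^2y^2,\quad5.5\,s^2y\le1.8\,s^2+4.3\,s^2y^2.
\]
Hence $G\ge\frac1{200}(y^2+s^2)$. Equality in $G\ge0$ gives \eqref{equality} as before.

\subsection{The case $m=2$.}

Here $\lambda=1$, $(\alpha,\beta)=(1,0)$ and $\mathcal S=\mathbb C$. The group $\mathrm{Spin}(4)$ acts transitively on pairs of unit half-spinors. So $\psi$ has the form \eqref{circle}, with $|\vartheta|\le\frac\pi4$, in some frame with $e_1=\eta$ and $e_2=\nu$. Then
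\[
p=xe_2,\quad v=e_2,\quad j_1=0,\quad z=y^2=w^2,\quad\chi=-w\psi^*,\quad\varpi=x\psi^*,\quad L=xw\,i\psi.
\]
With $B_b=(\xi_b,\psi^*)$, we have $P=xY-wB$. Since $x^2+w^2=1$,
\[
\tfrac12\sca{P,P'}\ge-\tfrac12\big(x|Y|+|w||B|\big)\big(|B|+|\zeta'|\big)\ge-\tfrac34|B|^2-\tfrac12|Y|^2-\tfrac12|\zeta'|^2.
\]
With \eqref{quad}, this shows that $\QQ+\NN$ is at least $\frac14$ times the squared norm.

We expand \eqref{even} at $\xi=\xi^0$, $S=0$, $Y=-(2+z)p$, $\zeta=-x(1+w)i\psi$. There $P=-2xp$ and $P'=-(1+2w)xp$, and the three terms of \eqref{even} take the values
\[
\tfrac14w^4(23+w^2),\qquad w^2(1+3w),\qquad\tfrac12w^3(1+2w)^2.
\]
The gradient has the components $x^2w(\frac12+w)\psi^*$ along $\xi_2$, $w^2(1+w)p$ along $Y$, and $xw(\frac12+w)i\psi$ along $\zeta$; the others vanish. Therefore
\begin{align*}
G&\ge w^2\Big(1+\tfrac72w+\tfrac{31}4w^2+2w^3+\tfrac14w^4-2\big(\tfrac12+w\big)^2-w^2(1+w)^2\Big)\\
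&\ge w^2\big(\tfrac12+\tfrac32w+4w^2\big).
\end{align*}
The last factor is positive, and equality in $G\ge0$ again gives \eqref{equality}. This completes the proof of Proposition \ref{key}, hence of Theorem \ref{A}.

\section{Einstein manifolds.}

We now turn to the field $W'$. We take $m$ large and choose $\varepsilon\in\frac k2+\mathbb Z$ with
\[
|\varepsilon-m^{3/4}|\le1.
\]
What matters is that both $\varepsilon/m$ and $\sqrt m/\varepsilon$ are small. In paragraph 5.1, $C$ denotes constants independent of $m$.

\subsection{A second pointwise inequality.}

Let $\psi$ solve \eqref{dirac}. We work at a point where, after scaling, $u=1$. Choose a spin frame in which $|\psi-\hat\psi_0|=\rho$, and put $Z=\nabla\psi-\Xi$.

\begin{lem}\label{taylor}
$F'\ge(4-Cm^{-1/4})|Z|^2-Cm^{3/4}\rho|Z|-Cm^{3/2}\rho^2$.
\end{lem}

\begin{proof}
Since $E_0=0$, we may replace $F'$ by $F'-4E_0$. For an arbitrary jet with $|\psi|=1$, write
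\[
F'-4E_0=4|\nabla\psi|^2+\Phi_2(\psi)(\nabla\psi,\nabla\psi)+\Phi_1(\psi)(\nabla\psi)+\Phi_0(\psi),
\]
where $\Phi_2(\psi)$ is a symmetric bilinear form and $\Phi_1(\psi)$ a linear form. The $\Phi_i$ are polynomials in $\psi$, of degree bounded independently of $m$.

The families $(\gamma_a\psi)$, $(i\gamma_a\psi)$ and $(\Gamma_a\psi)$ are orthonormal. So the Euclidean norms of $\nabla u$, $\nabla w$, $\nabla j$, $\nabla X$, $\nabla\hat X$, $\Theta$, $\theta$ and $\TT$ are at most $C|\nabla\psi|$, and $|j|,|X|,|w|\le1$. The operator norms of $\Sigma$ and $\nabla_j\hat\Sigma$ are at most $1$ and $C|\nabla\psi|$, so their Euclidean norms are at most $\sqrt n$ and $C\sqrt n|\nabla\psi|$. Also $|(D\psi,\psi)|\le\sqrt n|\nabla\psi|$. Inspecting $F_1,\dots,F_4$, we get, on the whole unit sphere,
\begin{gather*}
\|\Phi_2\|\le C\Big(\frac\varepsilon m+\frac{\sqrt m}\varepsilon\Big)\le Cm^{-1/4},\qquad
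\|\Phi_1\|\le C\Big(\sqrt m+\varepsilon+\frac{m^{3/2}}\varepsilon\Big)\le Cm^{3/4},\\
|\Phi_0|\le C(m+\varepsilon^2)\le Cm^{3/2}.
\end{gather*}
Along a great circle, the $\Phi_i$ are trigonometric polynomials of bounded degree. By Bernstein's inequality, their first two derivatives satisfy the same bounds. Now expand in $Z$:
\[
F'-4E_0=4|Z|^2+\Phi_2(\psi)(Z,Z)+\ell_\psi(Z)+c_\psi,
\]
where $\ell_\psi=8(\Xi,\cdot)+2\Phi_2(\psi)(\Xi,\cdot)+\Phi_1(\psi)$ and $c_\psi$ is the value at the jet $(\psi,\Xi)$. By Lemma \ref{critical}, $\ell_\psi$, $c_\psi$ and the differential of $c_\psi$ vanish at $\hat\psi_0$. Join $\hat\psi_0$ to $\psi$ by an arc of a great circle, of length at most $2\rho$. Since $|\Xi|\le Cm^{3/4}$, we obtain $\|\ell_\psi\|\le Cm^{3/4}\rho$ and $|c_\psi|\le Cm^{3/2}\rho^2$.
\end{proof}

The errors in $\rho$ are controlled by the following pointwise Hardy inequality.

\begin{lem}\label{hardy}
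Almost everywhere on $\{\psi\neq0\}$, $u^{-1}\Div(\rho^2j)\ge(2m-Cm^{3/4})\rho^2-2\rho|Z|$.
\end{lem}

\begin{proof}
Consider a point where the locally Lipschitz function $\rho^2$ is differentiable. Extend the chosen frame so that its connection coefficients at this point are those of the model frame. The constant section $\hat\psi_0$ then has derivative $\Xi-\nu\otimes\hat\psi_0$ at the point. The smooth function $2-2c$, with $c=(\psi/|\psi|,\hat\psi_0)$, touches $\rho^2$ from above there. Since $(\Xi,\hat\psi_0)=\nu$,
\[
\nabla c=(Z,\hat\psi_0-c\psi)+(1-c)\big(\nu+(\Xi,\psi)\big).
\]
Hence $|\nabla\rho^2|\le2\rho|Z|+(1+|\Xi|)\rho^2$. We conclude with $|j|\le u$ and $\Div j\ge2(\kappa-\varepsilon)u$.
\end{proof}

Add $m$ times the second inequality to the first, and use $2m\rho|Z|\le|Z|^2+m^2\rho^2$. The remaining coefficient of $\rho^2$ is $m^2-O(m^{7/4})$, which absorbs the errors of Lemma \ref{taylor}. With Lemma \ref{divs}, we have proved the following.

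\begin{prop}\label{key2}
There is $m_0$ such that, for $m\ge m_0$, every solution of \eqref{dirac} satisfies
\[
\Div(W'+m\rho^2j)\ge u\big(|Z|^2+\rho^2\big)+u\tr\RR-\frac{\RR(j,j)+\RR(X,X)}{mu}
\]
almost everywhere on $\{\psi\neq0\}$.
\end{prop}

\subsection{The uniqueness theorem.}

\begin{proof}[Proof of Theorem \ref{B}]
Assume (b) first, and let $\psi$ be given by Lemma \ref{exist}. Since $\RR\ge0$, the curvature terms in Proposition \ref{key2} add up to at least $(1-\frac2m)u\tr\RR\ge0$. So the flux of $W'+m\rho^2j$ through $\{r=R\}$ is a nonnegative and nondecreasing function of $R$.

On the other hand, $|\RR|\le\tr\RR$, so \eqref{divU'} gives
\[
\UU'(h)=O\big(e^{2r}(\tr\RR+e^{-2\tau r})\big),
\]
which is integrable. By Proposition \ref{flux}, our flux is an integrable function of $R$. It is therefore zero. It follows that $\rho=0$ and $Z=0$ almost everywhere on $\{\psi\ne0\}$. By \eqref{values} and continuity, the hypotheses of Lemma \ref{rigid} hold, and $(M,g)$ is isometric to $\CH$.

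In case (a), the asymptotics force $\RR=0$. The appendix provides a chart of order $m+\frac32<2m$, so (b) applies.
\end{proof}

\appendix
\section*{Appendix: the decay of Einstein metrics.}

We recall the standard argument showing that an Einstein manifold which is asymptotically complex hyperbolic of some order $\tau>0$ is so of every order less than $2m$. Write $C^{l,\sigma}_\tau=e^{-\tau r}C^{l,\sigma}$. We use the following theorem of Biquard (\cite[Proposition I.3.5 and Lemme I.4.3]{Biq}; see also \cite[\S1.2]{Mat}): on the symmetric two-tensors of $\CH$,
\[
\nabla^*\nabla-2\mathring R:\ C^{2,\sigma}_\tau\longrightarrow C^{0,\sigma}_\tau
\quad\text{is an isomorphism for }0<\tau<2m.
\]

Cut $h$ off inside a large ball. We get a metric $\tilde g$ on $\CH$ which equals $g$ near infinity. After decreasing $\tau$, we may assume that $\tilde g-g_0$ is as small as we like in $C^{2,\sigma}_\tau$.

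We look for a harmonic map $\exp V:(\CH,\tilde g)\to(\CH,g_0)$, with $V\in C^{3,\sigma}_\tau$. At $\tilde g=g_0$ and $V=0$, the linearized operator is $\nabla^*\nabla+2\kappa$, up to sign. For small $\tau$, it is an isomorphism onto $C^{1,\sigma}_\tau$, by the maximum principle and Schauder estimates. The implicit function theorem gives a small solution $V$, and $\exp V$ is then a smooth diffeomorphism.

Let $\hat g=g_0+\hat h$ be the push-forward of $\tilde g$, so that $\hat h\in C^{2,\sigma}_\tau$. The identity map from $\hat g$ to $g_0$ is harmonic. In this gauge,
\[
2(\ric_{\hat g}+2\kappa\hat g)=(\nabla^*\nabla-2\mathring R)\hat h+Q(\hat h),
\]
where $Q$ is at least quadratic in $(\hat h,\nabla\hat h,\nabla^2\hat h)$. The left-hand side has compact support and $Q(\hat h)\in C^{0,\sigma}_{2\tau}$. By Biquard's theorem, $\hat h\in C^{2,\sigma}_{\tau'}$ whenever $\tau'\le2\tau$ and $\tau'<2m$. Iterating, we reach every order less than $2m$.

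\end{document}
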